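\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\wT}{\widetilde T}
\newcommand{\wO}{\widetilde\Omega}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
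\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the diagonal dimension of smooth complex projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the diagonal dimension of a smooth complex projective variety from its arithmetic Kodaira--Spencer class. The formula is exact, except for some uniruled varieties, where it leaves two consecutive values.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n \ge 1$. Since Beilinson's work on $\PP^n$ \cite{be}, a standard way to study coherent sheaves on $X$ has been to resolve the structure sheaf $\OO_\Delta$ of the diagonal by external products $A \boxtimes B$. One such resolution gives a resolution of every sheaf on $X$, and it is natural to ask how short it can be.

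Allowing complexes and direct summands leads to the \emph{diagonal dimension} $\Ddim X$ of Ballard and Favero \cite{bf}. It is the least $d$ such that $\OO_\Delta$ is a direct summand of an object built from external products with $d$ cones. It bounds the Rouquier dimension of $X$ from above, and Rouquier's results \cite{ro} give
$$n \le \Ddim X \le 2n.$$

The invariant was studied systematically by Elagin and Lunts \cite{el}, who asked in particular how it behaves under products and in families (see also \cite{lp} for recent work on stacks). Few values have been computed. The lower bound is attained when there is a resolution like Beilinson's, as on Grassmannians, quadrics \cite[Exa.~7.8]{ro} and toric varieties \cite{fh, hhl}. Olander \cite{ol} proved that curves of positive genus have diagonal dimension $2$, as conjectured in \cite{el}. As far as we know, it has remained open whether the upper bound is ever attained when $n \ge 2$, even for a product of two curves.

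In this paper we determine the diagonal dimension in all dimensions, up to one ambiguity described below. The answer depends on the transcendental numbers needed to define $X$. Applying a derivation $\partial$ of the field $\C$ to the coefficients of the equations of $X$ gives a first order deformation, hence a class $\kappa(\partial) \in H^1(X,T_X)$, called the arithmetic Kodaira--Spencer class. These classes tell exactly when the upper bound is attained.

\begin{bthm}
\label{main1}
Let $X$ be a smooth irreducible complex projective variety of dimension $n \ge 2$.

Then $\Ddim X = 2n$ if and only if $\kappa(\partial)^n \ne 0$ in $H^n(X, \Lambda^n T_X)$ for some derivation $\partial$ of $\C$.
\end{bthm}

For the intermediate values we use an integer $\rho(X)$ between $0$ and $n$, the \emph{Kodaira--Spencer length} of $X$ (Definition \ref{rho}). It records where a certain Koszul complex of vector bundles on $X$ splits. It is at least the largest $j$ such that $\kappa(\partial)^j \neq 0$ for some $\partial$, and it equals that number on surfaces, on products of curves and on varieties defined over a field of transcendence degree at most one.

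\begin{bthm}
\label{main2}
Let $X$ be a smooth irreducible complex projective variety of dimension $n \ge 1$.

If $2\rho(X) > n$:
\begin{itemize}
\item[(i)] $\Ddim X = 2\rho(X)$.
\end{itemize}

If $2\rho(X) \le n$:
\begin{itemize}
\item[(ii)] $\Ddim X = n+1$ when $X$ is not uniruled;
\item[(iii)] $\Ddim X \in \{n, n+1\}$ when $X$ is uniruled.
\end{itemize}
\end{bthm}

In case (iii) both values occur, and we do not have a general criterion to tell them apart.

For example, if $C_1, \ldots, C_n$ are curves of positive genus, exactly $m$ of which cannot be defined over $\overline{\Q}$, then
$$\Ddim (C_1 \times \cdots \times C_n) = \max\{n+1, 2m\}.$$
Thus the square of an elliptic curve has diagonal dimension $3$ if the $j$-invariant is algebraic and $4$ if it is transcendental. It also follows that the values taken in dimension $n$ are precisely $n$, $n+1$ and the even integers between $n$ and $2n$. See Remarks \ref{curves} and \ref{hyp}.

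The bound $\Ddim X \ge 2\rho(X)$ holds because an external product, and also the cone of a morphism between two of them, deforms when only one factor of $X \times X$ is moved by a derivation. For the upper bound we make the derived category of $X$ a retract of that of a product of rational surfaces and a projective space, where the surfaces carry the same transcendental parameters as $X$. The kernel of the retraction comes from Goodwillie's theorem on relative $K$-theory \cite{go, chw}. The link between infinitesimal $K$-theory and differentials over $\Q$ that we use there is familiar from work on tangent spaces to Chow groups \cite{gg, dhy}.

All varieties below are smooth, projective and geometrically connected over a subfield of $\C$. Diagonal dimensions are always computed over $\C$.

\section{Notation and general facts on the diagonal}

We write $D(X)$ for the bounded derived category of coherent sheaves on $X$, and all functors are derived. The projections of a product $X \times Y$ are $p$ and $q$.

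\begin{defi}
An object of $D(X \times Y)$ has \emph{length at most $d$} if it is a direct summand of an object $\E_d$ for which there are exact triangles
$$\E_{s-1} \to \E_s \to A_s \boxtimes B_s \to \E_{s-1}[1], \qquad 0 \le s \le d,$$
with $\E_{-1}=0$, $A_s \in D(X)$ and $B_s \in D(Y)$. The diagonal dimension $\Ddim X$ is the least $d$ such that $\OO_\Delta \in D(X \times X)$ has length at most $d$.
\end{defi}

This agrees with \cite[Def.~2.15]{bf}, since direct summands can be taken at the last step only \cite[\S 2.2]{bv}. The definition also makes sense for smooth proper Deligne--Mumford stacks, one of which will appear in Section \ref{surfaces}.

\begin{remark}
\label{basic}
\
\begin{itemize}
\item[(i)] $\dim X \le \Ddim X \le 2 \dim X$ and $\Ddim \PP^n = n$.
\item[(ii)] $\Ddim (X \times Y) \le \Ddim X + \Ddim Y$.
\item[(iii)] Suppose that there are Fourier--Mukai functors $D(X) \to D(Y) \to D(X)$ such that $\OO_\Delta$ is a direct summand of the kernel of their composition. Then $\Ddim X \le \Ddim Y$. This applies if there is a fully faithful Fourier--Mukai functor $D(X) \to D(Y)$, for instance if $Y = X \times \PP^a$. It also applies if $X \to Y$ is a finite \'etale Galois cover.
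\end{itemize}
\end{remark}
\begin{proof}
For (i) see \cite[\S 7]{ro}, \cite[\S 2]{bf} and \cite{be}. For (ii) take the tensor product of two filtered complexes. In (iii), the kernel of the composition is obtained from $\OO_{\Delta_Y}$ by applying a Fourier--Mukai functor in each variable, and these functors send external products to external products. For a fully faithful functor one composes with an adjoint. For a Galois cover $f$, the kernel of $f^*f_*$ is the sum of the structure sheaves of the graphs of the deck transformations.
\end{proof}

We will need to represent the objects $\E_d$ by actual complexes.

\begin{lemma}
\label{model}
If $\Ddim X \le d$, then $\OO_\Delta$ is a direct summand, in $D(X \times X)$, of a complex
$$\E = \bigoplus_{s=0}^d A_s \boxtimes B_s \quad \hbox{with differential} \quad \delta = \delta_0 + \delta_1 + \cdots + \delta_d,$$
where $A_s, B_s$ are bounded complexes of vector bundles, $\delta_0$ is the sum of the differentials of the complexes $A_s \boxtimes B_s$, and $\delta_i$ lowers $s$ by $i$.
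\end{lemma}
\begin{proof}
Assume that $\E_{s-1}$ has this form, and represent $A_s, B_s$ by bounded complexes of vector bundles. The Koszul complex of $n+1$ forms of degree $m$ without common zeros on $X$ gives a bounded resolution of $\OO_X$ by sums of $\OO_X(-jm)$, $1 \le j \le n+1$. Tensor $A_s$ and $B_s$ with it. For $m \gg 0$, by Serre vanishing, there are no higher $\Ext$ groups from the terms of $A_s \boxtimes B_s$ to the terms of $\E_{s-1}$. Hence $A_s \boxtimes B_s[-1] \to \E_{s-1}$ is represented by a morphism of complexes, and we take its cone.
\end{proof}

\begin{defi}
Let $\dim X = n$ and $\K \in D(X \times Y)$. We denote by
$$\at(\K) : \K \to \K \otimes p^*\Omega_X[1]$$
the Atiyah class relative to $Y$, that is the connecting morphism of the sequence of principal parts along $X$. Its $n$-th exterior power is $\at^n(\K) : \K \to \K \otimes p^*\omega_X[n]$.
\end{defi}

\begin{remark}
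\label{hkr}
These morphisms are natural in $\K$. They commute with Fourier--Mukai functors in the second variable, because taking principal parts along $X$ does. By the Hochschild--Kostant--Rosenberg theorem, the powers of $\at(\OO_\Delta)$ induce an isomorphism $\Delta^*\OO_\Delta \cong \bigoplus_i \Omega_X^i[i]$ (see \cite[\S 4]{ca}). In particular the morphism $\Delta^*\OO_\Delta \to \omega_X[n]$ adjoint to $\at^n(\OO_\Delta)$ has a right inverse, and $\at^n(\OO_\Delta)$ generates the sheaf $\E xt^n(\OO_\Delta, \OO_\Delta \otimes p^*\omega_X) \cong \OO_\Delta$.
\end{remark}

\section{The Kodaira--Spencer length}

Let $k \subset \C$ be a finitely generated field over which $X$ is defined. We also write $X$ for a model over $k$, and $T_X$, $\Omega_X$, $\omega_X$ are relative to $k$. Set
$$U = \Omega_{k/\Q}, \qquad \Theta = U^* = {\rm Der}(k), \qquad R = \Sym \Theta, \qquad \m = R_{>0}.$$
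Let $\wO_X = \Omega_{X/\Q}$ and let $\wT_X$ be the dual vector bundle. There is an exact sequence
\begin{equation}
\label{abs}
0 \to T_X \to \wT_X \to \Theta \otimes \OO_X \to 0,
\end{equation}
whose connecting map is $\kappa : \Theta \to H^1(X,T_X)$. The derivations of $\C$ restrict onto $\Theta \otimes_k \C$, so this is the class of the introduction. Let $\TT_X = [\wT_X \to \Theta \otimes \OO_X]$, in degrees $0$ and $1$. Its exterior power
$$\Lambda^w \TT_X = [\Lambda^w \wT_X \to \Lambda^{w-1} \wT_X \otimes R_1 \to \cdots \to \OO_X \otimes R_w]$$
is a resolution of $\Lambda^w T_X$. The sum over $w$ of these complexes is a sheaf of differential graded algebras, in which multiplication by $\partial \in R_1$ represents, up to sign, the product with $\kappa(\partial)$.

More generally, for a graded $R$-module $M$ we have the Koszul complex
$$\Kos_X(M) = [\Lambda^n \wT_X \otimes M_0 \to \Lambda^{n-1} \wT_X \otimes M_1 \to \cdots \to \OO_X \otimes M_n]$$
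in degrees $0, \ldots, n$. Thus $\Kos_X(R) = \Lambda^n \TT_X \simeq \omega_X^{-1}$. The functor $\Kos_X$ is exact, so it extends to the derived category of graded $R$-modules by taking total complexes.

\begin{defi}
\label{rho}
Let $Q_j(X) = \Kos_X(R/\m^{j+1})$ be the quotient of $\Lambda^n\TT_X$ formed by its terms of degree at most $j$. The \emph{Kodaira--Spencer length} $\rho(X)$ is the least $j \ge 0$ such that
$$\omega_X^{-1} \to Q_j(X)$$
has a left inverse in $D(X)$.
\end{defi}

The condition says that $\Kos_X(\m^{j+1}) \to \Kos_X(R)$ is zero in $D(X)$. It holds for $j=n$, and if it holds for $j$ then it holds for $j+1$.

\begin{lemma}
\label{length}
\
\begin{itemize}
\item[(i)] $\rho(X)$ does not depend on $k$ or on the model.
\item[(ii)] $\rho(X \times X') \le \rho(X) + \rho(X')$.
\item[(iii)] If $\kappa(\partial)^j \ne 0$ for some $\partial \in \Theta$, then $\rho(X) \ge j$.
\item[(iv)] The converse of (iii) holds if $j = 1$, if $j=n$, or if $\dim \Theta \le 1$.
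\end{itemize}
\end{lemma}
\begin{proof}
Two models become isomorphic over a larger finitely generated field, so in (i) it is enough to extend $k$ to $k'$. Then $\TT_X$ is replaced by the direct sum of $\TT_X \otimes_k k'$ and of the complex given by the identity of ${\rm Der}(k'/k) \otimes \OO$. The inclusion and the projection induce morphisms in both directions between the two complexes $Q_j$, compatible with the maps from $\omega_X^{-1}$. This gives (i).

For (ii), the diagonal $\Theta \to \Theta \oplus \Theta$ extends to a quasi-isomorphism $\TT_{X \times X'} \to p^*\TT_X \oplus q^*\TT_{X'}$. If $n' = \dim X'$, it induces a morphism of complexes
$$\Lambda^{n+n'}\TT_{X \times X'} \to Q_j(X) \boxtimes Q_{j'}(X'),$$
which factors through $Q_{j+j'}(X \times X')$ for degree reasons. Now take the product of two left inverses.

For (iii), the surjection $R_j \otimes R(-j) \to \m^j$ gives morphisms
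$$R_j \otimes \Lambda^{n-j}T_X[-j] \simeq \Kos_X(R_j \otimes R(-j)) \to \Kos_X(\m^j) \to \Kos_X(R) \simeq \Lambda^n T_X.$$
Their composition corresponds to the map $R_j \to H^j(X,\Lambda^jT_X)$ sending $\partial^j$ to $\pm\kappa(\partial)^j$. If $\rho(X) < j$ the second arrow is zero, and (iii) follows.

The first arrow is an isomorphism if $j=n$ or if $\dim \Theta \le 1$, and the powers $\partial^j$ span $R_j$. This proves (iv) in these two cases. Finally, if $\kappa = 0$ then \eqref{abs} splits, hence so does $\Lambda^nT_X \to \Lambda^n\wT_X = Q_0(X)$.
\end{proof}

\section{Lower bounds for the diagonal dimension}

We prove two lower bounds, both by computing the Atiyah class of the complex in Lemma \ref{model}.

\begin{prop}
\label{low1}
For every variety $X$ we have $\Ddim X \ge 2\rho(X)$.
\end{prop}
\begin{proof}
Let $d = \Ddim X$ and $j = \lfloor d/2 \rfloor$. Take $\E$ as in Lemma \ref{model}, and enlarge $k$ so that $\E$ is defined over $k$. We omit $p^*$ from the notation.

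For a vector bundle $F$ on $X$, consider the sequence of principal parts over $\Q$
$$0 \to F \otimes \wO_X \to P(F) \to F \to 0.$$
The functor $P$ is $\Q$-linear, but in general it is not $k$-linear. The quotient $P(F)/(F \otimes U)$ is the usual bundle of principal parts over $k$. Setting $\cP = \bigoplus_s P(A_s) \boxtimes B_s$, we get an exact sequence of graded vector bundles
$$0 \to \E \otimes \wO_X \to \cP \xrightarrow{\ \pi\ } \E \to 0.$$
Let $\iota : \E \otimes U \to \cP$ be the inclusion. Its cokernel $\overline{\cP}$ is the complex of principal parts of $\E$ along the first factor.

\begin{claim}
\label{lift}
There is an endomorphism $\tilde\delta$ of $\cP$ of degree $1$ that does not raise $s$, induces the given differentials on $\E \otimes \wO_X$ and on $\overline{\cP}$, and satisfies $\tilde\delta^2 = \iota \gamma \pi$, where $\gamma : \E \to \E \otimes U$ lowers $s$ by at least $2$.
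\end{claim}
\begin{proof}
Let $\tilde\delta_0$ be the sum of the differentials of the complexes $P(A_s) \boxtimes B_s$. For $i \ge 1$, the components of $\delta_i$ lie in the complexes
$$\Hom^\bullet(A_s, A_{s-i}) \otimes_k \Hom^\bullet(B_s, B_{s-i}).$$
Lift each of them to an element $\sum \varphi \otimes \psi$ of the tensor product over $\Q$, and let $\sum P(\varphi) \boxtimes \psi$ be the corresponding component of $\tilde\delta_i$. The components of $\delta_1$ are cycles, since $\delta^2=0$. By the K\"unneth formula, a cycle is the sum of a boundary and of tensor products of cycles. Hence we can lift them to cycles, and then
$$\tilde\delta_0^2 = 0, \qquad \tilde\delta_0\tilde\delta_1 + \tilde\delta_1\tilde\delta_0 = 0.$$
The sum $\tilde\delta = \sum \tilde\delta_i$ induces the given differentials on $\E \otimes \wO_X$ and on $\overline{\cP}$. Thus $\tilde\delta^2$ vanishes on the first and has image in $\E \otimes U$, that is $\tilde\delta^2 = \iota\gamma\pi$. The two equations above say that $\gamma$ lowers $s$ by at least $2$.
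\end{proof}

\begin{claim}
\label{factor}
The morphism $\at^n(\E)$ factors through $\E \otimes Q_j(X)^*[n] \to \E \otimes \omega_X[n]$.
\end{claim}
\begin{proof}
As $\tilde\delta$ commutes with its square, $\gamma$ commutes with $\delta$. Therefore
$$(x,y) \mapsto (\tilde\delta x + \iota y, \ -\gamma\pi x - \delta y)$$
is a differential on $\cP' = \cP \oplus (\E \otimes U)[1]$. Since $\TT_X^* = [U \otimes \OO_X \to \wO_X]$, in degrees $-1$ and $0$, we obtain an exact sequence of complexes
\begin{equation}
\label{filt}
0 \to \E \otimes \TT_X^* \to \cP' \to \E \to 0.
\end{equation}
It maps quasi-isomorphically onto $0 \to \E \otimes \Omega_X \to \overline{\cP} \to \E \to 0$, so its connecting morphism is $\at(\E)$.

Give weight $s$ to $A_s \boxtimes B_s$ and to $P(A_s) \boxtimes B_s$. In $\TT_X^*$ give weight $0$ to $\wO_X$ and weight $2$ to the term of degree $-1$, and let weights add in tensor products. By Claim \ref{lift}, no differential in \eqref{filt} raises the weight. Hence \eqref{filt} is a strict exact sequence of filtered complexes, and $\at(\E)$ lifts to a morphism $\E \to \E \otimes \TT_X^*[1]$ of the filtered derived category. Iterating and antisymmetrizing, we lift $\at^n(\E)$ to a filtered morphism
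$$\E \to \E \otimes (\Lambda^n\TT_X)^*[n],$$
where the term of degree $-i$ of $(\Lambda^n\TT_X)^*$ has weight $2i$. The weights of $\E$ lie between $0$ and $d$. So this morphism factors through the part of weight at most $d$ of the target, which is contained in $\E \otimes Q_j(X)^*[n]$.
\end{proof}

Let $e : \omega_X \to C$ be the morphism to the cone of $Q_j(X)^* \to \omega_X$. By Claim \ref{factor} we have $(1 \otimes e) \circ \at^n(\E) = 0$. By naturality the same holds for the direct summand $\OO_\Delta$, over $\C$ and hence over $k$. By adjunction, the composition $\Delta^*\OO_\Delta \to \omega_X[n] \to C[n]$ is zero, and Remark \ref{hkr} gives $e=0$. Thus $Q_j(X)^* \to \omega_X$ has a right inverse. Dualizing, we get $\rho(X) \le j$.
\end{proof}

The second bound extends Olander's theorem on curves \cite{ol}. Here we work over $\C$.

\begin{prop}
\label{low2}
Let $X$ be a variety of dimension $n \ge 1$. Assume that $X$ is not uniruled, or that $K_X \cdot H^{n-1} > 0$ for some ample divisor $H$. Then $\Ddim X \ge n+1$.
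\end{prop}
\begin{proof}
If $X$ is not uniruled, then $K_X \cdot H^{n-1} \ge 0$ for every ample $H$ by \cite{mm}. If equality always holds, $K_X$ is numerically trivial by the Hodge index theorem, so it becomes trivial on a finite \'etale Galois cover \cite{bea}. By Remark \ref{basic}(iii) we can therefore assume that either $\omega_X \cong \OO_X$ or $K_X \cdot H^{n-1}>0$ for some $H$. Fix a nonzero rational section $\tau$ of $\omega_X$, regular in the first case.

Suppose that $\Ddim X \le n$, and take $\E$ as in Lemma \ref{model} with $d=n$. Let $F$ be the direct sum of the cohomology sheaves of $A_0, \ldots, A_n$, modulo torsion, and let $F_\eta$ be its generic fiber. A morphism $\chi : F \to F \otimes \omega_X^{-a}$, with $a \ge 0$, gives an endomorphism $\tau^a\chi$ of $F_\eta$. These endomorphisms span a $\C$-algebra $\Gamma$ of finite dimension. This is clear if $\omega_X$ is trivial, and in the other case comparison of slopes gives $\chi=0$ for $a \gg 0$.

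Choose a composition series of the $\Gamma \otimes \C(X)$-module $F_\eta$. Its simple factors are defined over $\C$, because $\Gamma$ modulo its radical is a product of matrix algebras over $\C$. Moreover $\Gamma$ contains the projections onto the summands of $F$. So $F_\eta$ has a basis, compatible with these summands, in which every element of $\Gamma$ is block triangular with constant diagonal blocks. In this basis,
\begin{equation}
\label{tri}
\hbox{the entrywise derivative of an element of $\Gamma$ is strictly block triangular.}
\end{equation}

On a dense affine open subset $X_0$, choose frames of the $A_s$ in which their differentials are constant and which induce the above bases in cohomology. Let $\nabla$ denote entrywise differentiation in these frames. On $X_0 \times X_0$ the class $\at(\E)$ is represented, up to sign, by $\nabla\delta = \nabla\delta_1 + \cdots + \nabla\delta_n$, which lowers $s$ by at least $1$. Hence $\at^n(\E)$ is, up to sign, the composition
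$$\E \to A_n \boxtimes B_n \xrightarrow{(\nabla\delta_1)^n} (A_0 \otimes \omega_X) \boxtimes B_0[n] \to \E \otimes p^*\omega_X[n].$$
By the K\"unneth formula for $\delta_1$, the middle arrow is homotopic to a sum of morphisms
$$\pm(\nabla\varphi_1 \wedge \cdots \wedge \nabla\varphi_n) \boxtimes \psi,$$
where $\varphi_s : A_s \to A_{s-1}$ and $\psi : B_n \to B_0$ are closed morphisms, of various degrees, defined on all of $X$.

For $A, B \in D(X)$, adjunction and duality for $\Delta$ give
$$\Hom(A \boxtimes B, \OO_\Delta) = \Hom(A,B^*), \qquad \Hom(\OO_\Delta, A \boxtimes B) = \Hom(B^*, A \otimes \omega_X^{-1}[-n]).$$
On a dense open subset, the class in $\E xt^n$ of a composition $\OO_\Delta \to A \boxtimes B \to \OO_\Delta \otimes p^*\omega_X[n]$ is, up to sign, the supertrace of the corresponding endomorphism of $A$. Indeed $A$ and $B$ are generically sums of shifts of $\OO_X$, and then this follows by bilinearity.

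Now the morphisms $A_0 \boxtimes B_0 \to \E \to \OO_\Delta$ and $\OO_\Delta \to \E \to A_n \boxtimes B_n$, together with the transpose of $\psi$, define, up to shifts, a morphism
$$\chi : A_0 \to B_0^* \to B_n^* \to A_n \otimes \omega_X^{-1}$$
in $D(X)$. It follows that the local class of $\at^n(\OO_\Delta)$ is generically a sum of supertraces of the endomorphisms $\pm(\nabla\varphi_1 \wedge \cdots \wedge \nabla\varphi_n)\chi$. We compute them on cohomology, where $\varphi_s$ and $\tau\chi$ belong to $\Gamma$. They all vanish by \eqref{tri}, contradicting Remark \ref{hkr}.
\end{proof}

\section{Rational surfaces of diagonal dimension two}
\label{surfaces}

For the upper bound we need surfaces whose diagonal dimension is as small as possible, but which depend on arbitrarily many parameters.

\begin{lemma}
\label{surf}
For every finitely generated field $k \subset \C$ there is a rational surface $S$ over $k$ such that:
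\begin{itemize}
\item[(i)] $\kappa : \Theta \to H^1(S,T_S)$ is injective;
\item[(ii)] $H^i(S,\Lambda^wT_S) = 0$ for $i>w$ and for $i=w=2$;
\item[(iii)] $\Ddim S = 2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\lambda_1, \ldots, \lambda_r$ consist of $0,1,2$ and of a transcendence basis of $k$. In the weighted projective plane $\PP(1,1,r-1)$, with coordinates $u,v,z$, blow up the points $p_i = (\lambda_i:1:0)$. Let $S$ be the minimal resolution of the resulting surface. Thus $S$ is a blow-up of a Hirzebruch surface, and $t = u/v$ defines a morphism $f : S \to \PP^1$ with $f_*\OO_S = \OO_{\PP^1}$, whose fiber over each $\lambda_i$ has a node.

If $\kappa(\partial)=0$, then $\partial$ lifts to a derivation $\tilde\partial$ of $\OO_S$, and hence of $\OO_{\PP^1}$. Therefore $g = \tilde\partial t$ is a polynomial in $t$ of degree at most $2$. At the node over $\lambda_i$ the function $t-\lambda_i$ lies in the square of the maximal ideal, so $\tilde\partial(t-\lambda_i)$ vanishes there. This means that $g(\lambda_i) = \partial\lambda_i$. The values $0,1,2$ give $g=0$, and then the others give $\partial=0$. This proves (i).

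As $S$ is rational, $H^1(\OO_S) = H^2(\OO_S)=0$. The bundles $\Omega_S \otimes \omega_S$ and $\omega_S^2$ have no sections on a general fiber of $f$, so (ii) follows from Serre duality.

To prove (iii) we work over $\C$. Let $\mathcal S$ be the blow-up of the smooth stack $\PP(1,1,r-1)$ at the points $p_i$, with exceptional curves $E_i$. It is the canonical stack of the singular surface above, and
$$\omega_{\mathcal S}^{-1} = \OO(r+1)(-E_1 - \cdots - E_r).$$
For a surface with quotient singularities, there is a fully faithful Fourier--Mukai functor from the derived category of the minimal resolution to that of the canonical stack \cite[\S 1]{iu}. By Remark \ref{basic} it is thus enough to show that $\Ddim \mathcal S \le 2$. Let $G$ be the direct sum of the line bundles
$$\OO(j)(-E_1 - \cdots - E_{j'}), \qquad 0 \le j' \le j \le r, \quad j - j' \le 1.$$

\begin{claim}
\label{tilt}
$G$ generates $D(\mathcal S)$, and $\Ext^i(G,G) = \Ext^i(G, G \otimes \omega_{\mathcal S}^{-1}) = 0$ for $i>0$.
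\end{claim}
\begin{proof}
The two bundles with the same $j \ge 1$ have quotient $\OO_{E_j}$. Hence the subcategory generated by $G$ contains all the $\OO_{E_j}$ and then also $\OO, \ldots, \OO(r)$. The latter generate the derived category of $\PP(1,1,r-1)$ \cite[\S 2]{ako}, so $G$ generates by the blow-up formula \cite{or}.

Consider a line bundle $L = \OO(e)(-\sum m_iE_i)$ with $e \ge -r$ and $-1 \le m_i \le 2$. Let $a$ be the sum of the positive $m_i$, and let $b$ be the number of $m_i$ equal to $2$. The direct image of $L$ is the subsheaf of $\OO(e)$ of sections vanishing to order $m_i$ at those $p_i$ with $m_i>0$, and $\OO(e)$ has no higher cohomology. So $L$ has no higher cohomology if $a=0$. The same holds if
\begin{equation}
\label{interp}
a \le e+1 \qquad \hbox{and} \qquad b \le \max\{0, e-r+2\},
\end{equation}
because then the vanishing conditions are independent on the forms $g(u,v) + zh(u,v)$, where $\deg g = e$ and $\deg h = e-r+1$.

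A summand $L$ of $G^* \otimes G$ has $|e| \le r$. Moreover there is an integer $c$ with $|c-e| \le 1$ such that $|c|$ of the $m_i$ are equal to the sign of $c$ and the others are zero. Hence $a=0$, or $a = c \le e+1$ and $b=0$. The bundle $L \otimes \omega_{\mathcal S}^{-1}$ has degree $e+r+1$, with $a = r+c$ and $b = \max\{0,c\}$, so it satisfies \eqref{interp}.
\end{proof}

We conclude as in \cite[\S 3]{bf}. By Claim \ref{tilt}, $D(\mathcal S)$ is equivalent to the derived category of $\Gamma = \End(G)$. The summands of $G$ are distinct line bundles, so the quiver of $\Gamma$ has no oriented cycles. Hence the global dimension of $\Gamma$ is finite, and it equals the largest $i$ such that $\Ext^i_\Gamma(\Gamma^*,\Gamma) \ne 0$. By Serre duality, $\Gamma^*$ corresponds to $G \otimes \omega_{\mathcal S}[2]$. So this group is $\Ext^{i-2}(G, G \otimes \omega_{\mathcal S}^{-1})$, which vanishes for $i>2$. It follows that the bimodule $\Gamma$ has a projective resolution of length at most $2$ \cite[\S 1]{ha}. Under the equivalence, this bimodule corresponds to $\OO_\Delta$ and projective bimodules correspond to sums of external products. Therefore $\Ddim \mathcal S \le 2$.
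\end{proof}

\section{Comparison with a variety of one dimension more}

In this section we give a criterion for the inequality $\Ddim X \le \Ddim Y$ when $\dim Y = \dim X+1$. The field $k$ is finitely generated, and $\wO^m_Z = \Omega^m_{Z/\Q}$ for any scheme $Z$.

For a scheme $Z$ essentially of finite type over $\Q$, let $HN_*(Z)$ be its negative cyclic homology over $\Q$. This is the Zariski hypercohomology of the complex $(C(\OO_Z)[[u]], b+uB)$, where $(C(\OO_Z),b)$ is the normalized Hochschild complex over $\Q$ and $B$ is Connes' operator. There is a natural Chern character $K_0(Z) \to HN_0(Z)$. We use the following case of Goodwillie's theorem \cite{go}, which passes from rings to schemes by Zariski descent (see \cite[\S\S 5--6]{chw}).

\begin{thm}[Goodwillie]
\label{good}
Let $W \subset W'$ be a closed immersion of schemes essentially of finite type over $\Q$, defined by a nilpotent ideal and having a retraction. Then the Chern character maps the kernel of $K_0(W') \to K_0(W)$ isomorphically onto the kernel of $HN_0(W') \to HN_0(W)$.
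\end{thm}

Let $W$ be a variety over $k$, let $V$ be a line bundle on $W$ and let $W' = \Spec(\OO_W \oplus V)$, with $V^2=0$. Then $\wO^1_{W'}|_W = \wO^1_W \oplus V$, which gives projections $\pi : \wO^{m+1}_{W'} \to \wO^m_W \otimes V$. For a vector bundle $\F$, we write $\At(\F)$ for its Atiyah class over $\Q$.

\begin{lemma}
\label{span}
As $\F$ runs over the vector bundles on $W'$, the classes $\pi(\tr \At(\F)^{m+1})$ span the $\Q$-vector space $H^{m+1}(W, \wO^m_W \otimes V)$.
\end{lemma}
\begin{proof}
The map $\mu(a_0 \otimes \cdots \otimes a_i) = \frac{1}{i!}a_0 \, da_1 \wedge \cdots \wedge da_i$ satisfies $\mu b = 0$ and $\mu B = d\mu$ \cite[\S 2.3]{lo}. Composing the Chern character with reduction modulo $u$ and with $\mu$, we get a natural homomorphism
$$h : K_0(Z) \to H^{m+1}(Z, \wO_Z^{m+1}).$$

\begin{claim}
\label{onto}
The map $\pi h : K_0(W') \to H^{m+1}(W,\wO_W^m \otimes V)$ is surjective.
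\end{claim}
\begin{proof}
The chains $v \otimes a_1 \otimes \cdots \otimes a_i$, with $v \in V$ and $a_1, \ldots, a_i \in \OO_W$, span a subcomplex $C(\OO_W,V)$ of $(C(\OO_{W'}),b)$. Since $B^2=0$ and $bB=-Bb$, the operator $B$ defines a morphism of complexes
$$C(\OO_W,V)[1] \to C(\OO_{W'})[[u]].$$
Its composition with the restriction to $W$ is zero. By Theorem \ref{good}, every class of $HN_0(W')$ that comes from the hypercohomology of $C(\OO_W,V)[1]$ is therefore the Chern character of an element of $K_0(W')$. On the other hand
$$\pi\mu B(v \otimes a_1 \otimes \cdots \otimes a_i) = \pm\tfrac{1}{i!} \, da_1 \wedge \cdots \wedge da_i \otimes v.$$
As $W$ is essentially smooth over $\Q$, the Hochschild--Kostant--Rosenberg theorem says that this is a quasi-isomorphism $C(\OO_W,V)[1] \to \bigoplus_i \wO^i_W \otimes V[i+1]$. The hypercohomology of the target in degree zero is $\bigoplus_i H^{i+1}(W, \wO_W^i \otimes V)$, and the claim follows.
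\end{proof}

\begin{claim}
\label{const}
There is $c \in \Q$ such that $h(\F) = c \tr \At(\F)^{m+1}$ for every vector bundle $\F$ on a scheme that is projective over a finitely generated field of characteristic zero.
\end{claim}
\begin{proof}
Both sides are additive and commute with pullback. For $N > m$ the space $H^{m+1}(\PP^N_\Q, \Omega^{m+1})$ is spanned by $\At(\OO(1))^{m+1}$. This defines $c$, independently of $N$, and proves the formula for globally generated line bundles. On a projective scheme $1-[\OO(1)]$ is nilpotent in $K_0$, so $[\F]$ is an integral combination of classes $[\F(i)]$ with $i \gg 0$. Hence the formula holds for all line bundles, and in general we can assume that $\F$ is globally generated. We are then reduced to the universal quotient bundle on a Grassmannian. Pullback to the complete flag variety is injective on Hodge cohomology, and there the class of this bundle is a sum of classes of line bundles.
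\end{proof}

The lemma follows from the two claims.
\end{proof}

For $W = X \times Y$, the inclusion $p^*T_X \subset \wT_W$ gives a morphism $\omega_X^{-1} \to p_*\Lambda^n\wT_W$ in $D(X)$, where $n = \dim X$.

\begin{prop}
\label{crit}
Let $X$ and $Y$ be varieties over $k$, of dimensions $n$ and $n+1$, and let $W = X \times Y$. Assume that $\omega_X^{-1} \to p_*\Lambda^n\wT_W$ has a left inverse in $D(X)$.

Then $\Ddim X \le \Ddim Y$.
\end{prop}
\begin{proof}
Set $V = p^*\omega_X^{-1} \otimes q^*\omega_Y$. Fix a nonzero $\theta \in H^n(X,\omega_X)$, and use the same letter for its pullbacks by $p$.

\begin{claim}
\label{kernel}
There is a vector bundle $\E$ on $W$ such that $\theta \cup \at^n(\E) \ne 0$ in $\Ext^{2n}(\E, \E \otimes p^*\omega_X^2)$.
\end{claim}
\begin{proof}
Tensoring the hypothesis with $\omega_X^2$, we see that $\theta$ has nonzero image in $H^n(W, \Lambda^n\wT_W \otimes p^*\omega_X^2)$. The Serre dual of this space is $H^{n+1}(W, \wO_W^n \otimes V)$. So the composition
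$$H^{n+1}(W, \wO^n_W \otimes V) \to H^{n+1}(W, p^*\omega_X \otimes V) \xrightarrow{\ \theta \cup\ } H^{2n+1}(W,\omega_W)$$
is not zero. By Lemma \ref{span}, it is nonzero on $\pi(\tr \At(\F)^{n+1})$ for some vector bundle $\F$ on $W'$. Let $\E = \F|_W$. Under the projection $\wO^1_{W'}|_W \to p^*\Omega_X \oplus V$, the class $\At(\F)$ goes to $\at(\E) + \sigma$ for some $\sigma \in \Ext^1(\E,\E \otimes V)$. By the cyclic invariance of the trace, the nonzero class just found is
$$\pm (n+1) \, \theta \cup \tr(\sigma \circ \at^n(\E)).$$
Hence $\theta \cup \at^n(\E) \ne 0$.
\end{proof}

We now extend scalars to $\C$. Let $\Phi : D(X \times X) \to D(X \times Y)$ be the Fourier--Mukai functor with kernel $\E$, applied in the second variable, so that $\Phi(\OO_\Delta) = \E$. Its left adjoint $\Psi$ is also a Fourier--Mukai functor in the second variable. Let $\varepsilon : \Psi(\E) \to \OO_\Delta$ be the counit, and set
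$$\alpha = \theta \cup \at^n(\OO_\Delta) : \OO_\Delta \to \OO_\Delta \otimes p^*\omega_X^2[2n] \cong \OO_\Delta \otimes \omega_{X \times X}[2n].$$
By Remark \ref{hkr} and Claim \ref{kernel} we have $\Phi(\alpha) = \theta \cup \at^n(\E) \ne 0$. By adjunction, $\alpha\varepsilon \ne 0$. Serre duality on $X \times X$ then gives a morphism $\eta : \OO_\Delta \to \Psi(\E)$ such that $\alpha\varepsilon\eta \ne 0$. So $\varepsilon\eta$ is a nonzero element of $\End(\OO_\Delta) = \C$, and $\OO_\Delta$ is a direct summand of $\Psi(\E)$. We conclude by Remark \ref{basic}(iii).
\end{proof}

\section{The diagonal dimension of a projective variety}

We will apply Proposition \ref{crit} to a product of the surfaces of Lemma \ref{surf} and a projective space. Each surface accounts for one unit of Kodaira--Spencer length.

\begin{prop}
\label{upper}
Let $X$ be a variety of dimension $n$ with $2\rho(X) \le n+1$. Then $\Ddim X \le n+1$.
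\end{prop}
\begin{proof}
Let $X$ be defined over $k$, let $S$ be as in Lemma \ref{surf}, and set
$$\rho = \rho(X), \qquad Y = S^\rho \times \PP^{n+1-2\rho}, \qquad W = X \times Y.$$
Then $\dim Y = n+1$, and $\Ddim Y \le n+1$ by Remark \ref{basic}. So it is enough to verify the hypothesis of Proposition \ref{crit}.

Let $\N = \Lambda^\bullet\wT_Y \otimes R$ be the Koszul complex of $\wT_Y \to \Theta \otimes \OO_Y$, with $\Lambda^b\wT_Y \otimes R_i$ in cohomological degree $-b$ and in internal degree $b+i$. It is a complex of sheaves of graded $R$-modules, and its part of internal degree $w$ is $\Lambda^w\TT_Y[w] \simeq \Lambda^wT_Y[w]$. Let $N$ be its total \v{C}ech complex for a finite affine cover of $Y$. Then $N$ is a complex of graded $R$-modules with a unit $R \to N$, and
\begin{equation}
\label{coh}
H^i(N) = \bigoplus_w H^{w+i}(Y,\Lambda^wT_Y).
\end{equation}
We normalize the sign of $\kappa$ so that $\partial \in \Theta$ acts on \eqref{coh} as the product with $\kappa(\partial)$.

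\begin{claim}
\label{push}
The morphism $\Kos_X(R) \to \Kos_X(N)$ is isomorphic to $\omega_X^{-1} \to p_*\Lambda^n\wT_W$.
\end{claim}
\begin{proof}
The bundle $\wT_W$ consists of the pairs in $p^*\wT_X \oplus q^*\wT_Y$ with the same image in $\Theta \otimes \OO_W$. Changing the sign of the second entry, we identify it with the kernel of the sum
$$p^*\wT_X \oplus q^*\wT_Y \to \Theta \otimes \OO_W.$$
The $n$-th exterior power of this two-term complex is a resolution of $\Lambda^n\wT_W$, with terms
$$(\Lambda^a\wT_X \boxtimes \Lambda^b\wT_Y) \otimes R_i \quad \hbox{in degree } i, \qquad a+b+i=n.$$
Computing its direct image with the given cover of $Y$, we obtain $\Kos_X(N)$. The terms with $b=0$ form the subcomplex $p^*\Kos_X(R)$, whose inclusion induces $p^*\Lambda^nT_X \subset \Lambda^n\wT_W$.
\end{proof}

\begin{claim}
\label{quot}
The quotient map $R \to R/\m^{\rho+1}$ factors through $R \to N$ in the derived category of graded $R$-modules.
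\end{claim}
\begin{proof}
On a projective space the bundles $\Lambda^wT$ have no higher cohomology. Hence \eqref{coh}, Lemma \ref{surf}(ii) and the K\"unneth formula give
$$H^i(N) = 0 \ \hbox{ for } i>0, \qquad H^0(N) = \big(k \oplus H^1(S,T_S)\big)^{\otimes\rho}.$$
The product of two elements of $H^1(S,T_S)$ in the same factor is zero, and $\partial$ acts as the sum of the products with $\kappa(\partial)$ in the $\rho$ factors. By the vanishing there is a truncation morphism $N \to H^0(N)$. It remains to find a homomorphism of graded $R$-modules $\phi : H^0(N) \to R/\m^{\rho+1}$ with $\phi(1)=1$.

By Lemma \ref{surf}(i), $\kappa$ has a linear left inverse $\ell : H^1(S,T_S) \to \Theta$. Let $x$ be a pure tensor with entries $\xi_1, \ldots, \xi_w \in H^1(S,T_S)$ in $w$ of the factors and $1$ in the others. Set
$$\phi(x) = \frac{(\rho-w)!}{\rho!} \, \ell(\xi_1) \cdots \ell(\xi_w).$$
The element $\partial x$ is the sum of the $\rho-w$ tensors obtained by replacing one entry $1$ with $\kappa(\partial)$. Hence $\phi(\partial x) = \partial\phi(x)$ for $w<\rho$, while for $w=\rho$ both sides vanish.
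\end{proof}

By the two claims, the morphism $\omega_X^{-1} \to Q_\rho(X)$ factors through $\omega_X^{-1} \to p_*\Lambda^n\wT_W$. The former has a left inverse by the definition of $\rho$, hence so does the latter.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
Set $\rho = \rho(X)$. Suppose first that $2\rho>n$, and let $X' = X \times \PP^{2\rho-n-1}$. Then $\dim X' = 2\rho-1$, and $\rho(X') \le \rho$ by Lemma \ref{length}. Remark \ref{basic}(iii) and Proposition \ref{upper} give
$$\Ddim X \le \Ddim X' \le 2\rho.$$
The opposite inequality is Proposition \ref{low1}. This proves (i).

If $2\rho \le n$, then $n \le \Ddim X \le n+1$ by Remark \ref{basic}(i) and Proposition \ref{upper}. This gives (iii), and (ii) follows from Proposition \ref{low2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Since $2n>n+1$, Theorem \ref{main2} shows that $\Ddim X = 2n$ if and only if $\rho(X)=n$. By Lemma \ref{length}(iii) and (iv), this holds if and only if $\kappa(\partial)^n \ne 0$ for some $\partial$.
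\end{proof}

We end with some examples.

\begin{remark}
\label{curves}
Let $X = C_1 \times \cdots \times C_n$ be a product of curves of positive genus, exactly $m$ of which cannot be defined over $\overline{\Q}$. Then $\rho(X)=m$ and $\Ddim X = \max\{n+1,2m\}$. Together with $\PP^n$, these varieties realize every value allowed by Theorem \ref{main2}. Moreover both values in Theorem \ref{main2}(iii) occur for every $n \ge 2$.
\end{remark}
\begin{proof}
For a curve, $\kappa$ is the differential of the map from $\Spec k$ to the moduli stack. So it vanishes exactly when the curve can be defined over $\overline{\Q}$, and Lemma \ref{length} gives $\rho(X) \le m$. For a general $\partial$, the classes $\kappa(\partial)$ of the $m$ remaining curves are all nonzero. Then $\kappa(\partial)^m \ne 0$ on $X$ by the K\"unneth formula, so $\rho(X)=m$. As $X$ is not uniruled, Theorem \ref{main2} gives the formula.

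For the last assertion, take $\PP^n$ and $C \times \PP^{n-1}$, where $C$ has genus at least $2$. The second variety has $\rho \le 1$, and $K \cdot H^{n-1}>0$ when $H$ has sufficiently large degree on $\PP^{n-1}$. So it has diagonal dimension $n+1$ by Proposition \ref{low2}.
\end{proof}

\begin{remark}
\label{hyp}
Let $X \subset \PP^{n+1}$ be a smooth hypersurface of degree $d \ge n+2$. Then $\Ddim X = n+1$ if the coefficients of its equation are algebraic, and $\Ddim X = 2n$ if they are algebraically independent over $\Q$.
\end{remark}
\begin{proof}
In the first case $\rho(X)=0$ and $X$ is not uniruled. In the second case, for every form $g$ of degree $d$ there is a derivation $\partial$ sending the equation of $X$ to $g$. Let $J$ be the Jacobian ring. The map $H^0(\omega_X) \to H^n(\OO_X)$ induced by $\kappa(\partial)^n$ is, up to a nonzero constant, the multiplication $g^n : J_{d-n-2} \to J_{(n+1)d-n-2}$ \cite[Ch.~6]{vo}. The target is nonzero, $J$ is generated in degree one, and the powers $g^n$ span $J_{nd}$. So this map is nonzero for some $g$, and $\rho(X)=n$.
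\end{proof}

\end{document}
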